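\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}

\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\G{{\Gamma}}
\def\g{{\gamma}}
\def\Gcal{{\mathcal G}}
\def\Pcal{{\mathcal P}}
\def\Tcal{{\mathcal T}}
\def\Sf{{\mathfrak S}}
\def\gf{{\mathfrak g}}
\def\nf{{\mathfrak n}}
\def\pf{{\mathfrak p}}
\def\zf{{\mathfrak z}}
\def\la{\langle}
\def\ra{\rangle}
\newcommand\ad{\operatorname{ad}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Hess{\operatorname{Hess}}
\newcommand\Isom{\operatorname{Isom}}
\newcommand\sym{\operatorname{Sym}}
\newcommand\tr{\operatorname{tr}}
\newcommand\GL{\operatorname{GL}}
\newcommand\SL{\operatorname{SL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
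\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[Dirichlet domains of lattices]{Dirichlet domains of lattices in semisimple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Dirichlet domain of a lattice in a semisimple Lie group, formed with the Killing metric of the symmetric space, has finitely many sides, with a bound that does not depend on its center. We determine all invariant Riemannian metrics for which this holds. We also answer a question of Kapovich on Selberg's variant of these domains: for a nonuniform lattice in $\SL(n,\RR)$, $n\ge 3$, they are always finite-sided if the lattice is of inner type, and never if it is of outer type.
\end{abstract}

\maketitle

\section*{Introduction}
A set of vectors with nonnegative integer coordinates has only finitely many minimal elements. This is Dickson's lemma, and Looijenga made it a tool of reduction theory in his work on groups acting on convex cones. On a cone with finitely many rational generators, a family of nonnegative integral linear forms has a finite subfamily with the same infimum (\cite{looij}, Lemma 3.7). The generators are allowed to lie at infinity, so that this controls an entire cusp. Among the results he builds on it are the Siegel property and the existence of polyhedral fundamental domains cut out by an orbit of linear forms (\cite{looij}, Theorem 3.8 and Application 4.14). We apply the same idea to a problem that is not linear.

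Let $X$ be a symmetric space of noncompact type and $\G$ a lattice in its isometry group. The \emph{Dirichlet domain} with center $y\in X$ consists of the points that are at least as close to $y$ as to any other point of $\G y$. Do finitely many of these inequalities suffice? This is clear if $\G$ is uniform. For the hyperbolic plane it is a theorem of Siegel \cite{siegel}, and it is also known for real hyperbolic spaces of any dimension (see \cite{bowditch}). In higher rank we know of no earlier answer for any irreducible nonuniform lattice, $\SL(3,\ZZ)$ included. Classical reduction theory supplies fundamental sets with finitely many neighbors, but these are not defined by the metric. A conjecture of Siegel, proved by Ding \cite{ding} for $\SL(n,\ZZ)$ and by Ji \cite{ji} and Leuzinger \cite{leuzinger} in general, says that they compute the distance in $\G\backslash X$ up to a bounded error. That is too coarse for our question, because far out in a cusp an unbounded number of orbit points are nearest up to an arbitrarily small error.

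We show that the answer is yes for every lattice and every center if $X$ has its Killing metric, and hence whenever $X$ is irreducible. The number of sides has a bound that depends on $\G$ only. In fact, on a suitable fundamental set the distance in $\G\backslash X$ is \emph{exactly} the minimum of finitely many of the functions $d(x,\g y)$. If $X$ is reducible, its factors can be rescaled independently, and the answer turns out to depend on how this is done. Theorem \ref{thm:main} gives the precise condition, and when it fails no Dirichlet domain is finite-sided. This happens for a Hilbert modular group acting on a product of hyperbolic planes of unequal curvature.

For subgroups of $\SL(n,\RR)$, Selberg \cite{selberg} replaced the distance by the invariant $\tr(xy^{-1})$ in order to obtain domains with linear walls. Kapovich \cite{kapovich} asked which Anosov subgroups have finite-sided domains of this kind, and whether nonuniform lattices do. The first question was taken up by Davalo and Riestenberg \cite{dr}; see also Du \cite{du}. For $\SL(n,\ZZ)$ and a rational center, the second is answered by Application 4.14 of \cite{looij}. Theorem \ref{thm:selberg} answers it for all lattices and all centers. The answer is yes for the lattices that come from central simple algebras over $\QQ$ and no for those that come from hermitian forms.

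Section 1 isolates the finiteness property we are after and derives its formal consequences. Section 2 contains the argument with Dickson's lemma. In Section 3 we state the main theorem and prove its positive part, and in Section 4 its negative part. Section 5 is about Selberg's domains.
\\

\emph{Sources.}
Besides Looijenga's lemma we use two ideas that are not ours. That Siegel sets lie in rational polyhedral cones is part of Ash's reduction theory for self-dual cones (\cite{amrt}, Ch.\ II), and Lemma \ref{lemma:cone} is the version for an arbitrary representation. The passage from linear invariants to the distance is the `sum of squared logarithms inequality' of B\^irsan, Neff and Lankeit \cite{bnl}, proved in all dimensions by Borisov, Neff, Sra and Thiel \cite{bnst}. We include a proof by an integral formula, a method that has been used for this inequality by \v{S}ilhav\'y and by Sra.
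\\

\emph{Conventions.} A symmetric space has no compact or Euclidean factor. Its \emph{Killing metric} is the one defined by the Killing form $B$ of the real Lie algebra of its isometry group. The multiples of this metric are the invariant Einstein metrics. The $\G$-stabilizer of a point $y$ is denoted $\G_y$.

\section{Reduction Pairs}\label{section:pairs}

We treat two situations at the same time. In each we have a symmetric space $X$, a group $\G$ acting on it and an invariant function $\delta$ on $X\times X$.
\begin{enumerate}
\item[(R)] $\G$ is a lattice in $\Isom(X)$ and $\delta$ is the Riemannian distance $d$.
\item[(S)] $X$ is the space of positive definite symmetric $n\times n$ matrices of determinant one, $\G$ is a lattice in $\SL(n,\RR)$ acting by $x\mapsto \g x\g^t$, and $\delta(x,y)=\tr(xy^{-1})$.
\end{enumerate}
In either case $\delta$ is continuous, and a bound on $\delta(x,y)$ implies a bound on $d(x,y)$. We write $\g x$ for the action and put
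\[
D(y):=\{x\in X\,|\, \delta(x,y)\le \delta(x,y')\text{ for all } y'\in\G y\}.
\]
Then $\g D(y)=D(\g y)$, and the sets $D(y')$, $y'\in \G y$, form a locally finite closed covering of $X$. We call $y'\in\G y-\{y\}$ a \emph{neighbor} of $y$ if $D(y')$ meets $D(y)$. We say that $D(y)$ is \emph{finite-sided} if finitely many of the displayed inequalities already define it.

\begin{lemma}\label{lemma:path}
Any $x\in X$ can be joined to any $y\in X$ by a path $(x_t)_{0\le t\le 1}$ with the following property: if $y'\ne y$ and $\delta(x,y)\le\delta(x,y')$, then $\delta(x_t,y)<\delta(x_t,y')$ for all $t>0$.
\end{lemma}
\begin{proof}
In case (R) take the geodesic segment. We may assume $x\neq y$. Then $d(x_t,y')\ge d(x,y')-d(x,x_t)\ge d(x_t,y)$. Equality would put $y'$ on the ray from $x$ through $x_t$ at the same distance as $y$, so that $y'=y$. In case (S) take $(1-t)x+ty$, rescaled to determinant one. The function $\delta$ is linear in its first variable, and $\delta(y,y')>n=\delta(y,y)$ by the inequality of the arithmetic and geometric means.
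\end{proof}

\begin{definition}
A \emph{reduction pair} for $\G$ consists of an open subset $\Sf\subset X$ with $\G\Sf=X$ and a finite subset $F\subset\G$ such that
\[
\min_{\g\in\G}\delta(x,\g y)=\min_{\g\in F}\delta(x,\g y)\quad\text{for all } x,y\in\Sf .
\]
\end{definition}

Note that if $E\subset\G$ is finite, then for $x,y\in E\Sf$ the minimum on the left is attained in the finite set $EFE^{-1}$.

\begin{proposition}\label{prop:consequences}
Let $(\Sf,F)$ be a reduction pair for $\G$ and let $y\in X$. Then:
\begin{enumerate}
\item[$(i)$] each of $\Sf$ and $D(y)$ is covered by finitely many $\G$-translates of the other;
\item[$(ii)$] the number of neighbors of $y$ has a bound independent of $y$;
\item[$(iii)$] $D(y)$ is defined by the inequalities attached to the neighbors of $y$, and so is finite-sided.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume $y\in\Sf$. We first show that if $y'\in\G y$ is such that $D(y')$ meets $\Sf$, then $y'\in Fy$. Move a common point slightly towards $y'$ along the path of Lemma \ref{lemma:path}. This gives an $x\in\Sf$ for which $y'$ is the only minimum point of $\delta(x,\cdot)$ on $\G y$. So indeed $y'\in Fy$.

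It follows that $\Sf\subset F\cdot D(y)$. If $x\in D(y)$, choose $\g\in\G$ with $\g x\in\Sf$. Then $\g y\in Fy$, that is, $\g\in F\G_y$. Hence $D(y)\subset\G_yF^{-1}\Sf$, which proves $(i)$. If $x$ also lies in $D(y')$, then $\g y'\in Fy$ as well, so that $y'\in\G_yF^{-1}Fy$. So $y$ has at most $|\G_y|\,|F|^2$ neighbors. A lattice has a torsion free subgroup of finite index, and that index bounds $|\G_y|$. This proves $(ii)$.

Suppose that $x$ satisfies the inequalities attached to the neighbors of $y$, and let $(x_t)$ be the path from $x$ to $y$. Let $t$ be minimal with $x_t\in D(y)$. If $t>0$, then $x_t$ satisfies these inequalities strictly, and so lies in no $D(y')$ with $y'\ne y$. By local finiteness it is then an interior point of $D(y)$, contrary to the choice of $t$. So $x\in D(y)$.
\end{proof}

\begin{proposition}\label{prop:permanence}
A reduction pair for $\G$ exists in each of the following cases:
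\begin{enumerate}
\item[$(i)$] $\G$ is uniform;
\item[$(ii)$] we are in case {\rm (R)} and $(X,\G)$ is a product of pairs $(X_i,\G_i)$, each of which has a reduction pair;
\item[$(iii)$] a normal subgroup $\G'\subset\G$ of finite index has a reduction pair.
\end{enumerate}
\end{proposition}
\begin{proof}
For $(i)$ take $\Sf$ bounded. Only finitely many $\g$ then satisfy $\delta(x,\g y)\le\delta(x,y)$ for some $x,y\in\Sf$. For $(ii)$ take the product of the reduction pairs.

For $(iii)$, let $(\Sf,F)$ be a reduction pair for $\G'$, denote the domains of $\G'$ by $D'(y)$, and let $R\subset\G$ represent the cosets of $\G'$. For $g\in R$ we have $gD'(y)=D'(gy)$. Applying \ref{prop:consequences}-$(i)$ to $y$ and to $gy$, we find that $g\Sf$ is covered by finitely many $\G'$-translates of $D'(gy)$ and hence of $\Sf$. So $\Sf\cup R\Sf\subset E\Sf$ for a finite $E\subset\G'$. Then $(\Sf, EFE^{-1}R)$ is a reduction pair for $\G$.
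\end{proof}

\section{Siegel Sets and Rational Cones}\label{section:cones}

In this section $\Gcal$ is a connected semisimple $\QQ$-algebraic group and $\G\subset\Gcal(\QQ)$ an arithmetic subgroup. We fix a minimal parabolic $\QQ$-subgroup $\Pcal$, a maximal $\QQ$-split torus $\Tcal\subset\Pcal$, and a maximal compact subgroup $K\subset\Gcal(\RR)$ whose Cartan involution acts on $\Tcal$ by inversion. We put $X=\Gcal(\RR)/K$ and denote its base point by $o$. The roots of $\Tcal$ in the unipotent radical of $\Pcal$ are called positive, and $A^+$ is the set of $a\in\Tcal(\RR)^\circ$ on which all positive roots are $\ge 1$.

The main theorem of reduction theory (\cite{borel}, \S\S 13 and 15) provides a finite set $\Xi\subset\Gcal(\QQ)$ and a relatively compact subset $\omega\subset\Pcal(\RR)$ such that
\[
\Sf:=\Xi\,\omega A^+o
\]
satisfies $\G\Sf=X$. (The usual statement has a translate of $A^+$, which we have absorbed in $\omega$.) We take $\omega$ open. Since $\Pcal(\RR)$ is transitive on $X$, the set $\Sf$ is then open too.

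\begin{definition}
A \emph{model} is a representation $U$ of $\Gcal$ defined over $\QQ$, together with a $K$-invariant positive definite tensor $u\in\sym^2U(\RR)$ for which the weight spaces of $\Tcal$ are orthogonal. For $x=go$ we put $u_x:=gu$. This tensor has an inverse $u_x^{-1}\in\sym^2U(\RR)^*$, and we define
\[
t_U(x,y):=\la u_x,u_y^{-1}\ra=\tr(u_xu_y^{-1}).
\]
\end{definition}

The dual and the exterior powers of a model are again models. The following theorem is the source of all our positive results in higher rank. Its point is that one element of $F$ serves for all $x$, $y$ and $U$.

\begin{theorem}\label{thm:dickson}
For every finite collection of models there is a finite subset $F\subset\G$ with the following property. For every $\g\in\G$ there is a $\varphi\in F$ such that
\[
t_U(x,\varphi y)\le t_U(x,\g y)
\]
for all $x,y\in\Sf$ and all $U$ in the collection.
\end{theorem}

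We need a lemma first.

\begin{lemma}\label{lemma:cone}
For every model $U$, the set $\{u_x\}_{x\in\Sf}$ lies in a convex cone spanned by finitely many positive semidefinite elements of $\sym^2U(\QQ)$.
\end{lemma}
\begin{proof}
The class of such cones is closed under finite sums and under $\Gcal(\QQ)$, so we may assume $\Xi=\{1\}$. Write $u=\sum_\lambda u_\lambda$, with $u_\lambda$ positive definite on the weight space $U_\lambda$. Fix $a_0\in A^+$ on which the positive roots are $>1$ and the weights of $U$ take distinct values.

Given $a\in A^+$, number the weights $\lambda_1,\dots,\lambda_m$ so that the pairs $(\lambda_i(a),\lambda_i(a_0))$ decrease lexicographically. Adding a positive root to a weight increases this pair. So $U_i:=U_{\lambda_1}+\cdots+U_{\lambda_i}$ is $\Pcal$-invariant, and it is defined over $\QQ$. Put $v_i:=u_{\lambda_1}+\cdots+u_{\lambda_i}$, $s_i:=\lambda_i(a)^2$ and $s_{m+1}:=0$. Then for $p\in\omega$,
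\[
pau=\sum_{i=1}^m(s_i-s_{i+1})\,pv_i ,
\]
with nonnegative coefficients. The set $\omega v_i$ is relatively compact in the open cone of positive definite elements of $\sym^2U_i(\RR)$. It therefore lies in the cone spanned by finitely many rational points of that open cone. As there are only finitely many numberings of the weights, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dickson}]
For each $U$ in the collection we apply Lemma \ref{lemma:cone} to $U$ and to $U^*$. This gives finite sets $V_U\subset\sym^2U(\QQ)$ and $V'_U\subset\sym^2U(\QQ)^*$ of positive semidefinite tensors, whose spanned cones contain $u_x$ resp.\ $u_y^{-1}$ for all $x,y\in\Sf$. The numbers
\[
\la v,\g v'\ra\qquad(v\in V_U,\ v'\in V'_U,\ \g\in\G)
\]
are nonnegative, being pairings of semidefinite tensors. Since $\G$ preserves a lattice in $U(\QQ)$, we can rescale the generators to make all of them integers.

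Letting $U$, $v$ and $v'$ vary, we get a map $\G\to\ZZ_{\ge0}^M$. By Dickson's lemma its image has finitely many minimal elements for the coordinatewise order. Let $F$ be a finite subset of $\G$ that maps onto these. Then for every $\g$ there is a $\varphi\in F$ with $\la v,\varphi v'\ra\le\la v,\g v'\ra$ for all $U$, $v$ and $v'$. Since $t_U(x,\g y)=\la u_x,\g u_y^{-1}\ra$, the theorem follows by bilinearity.
\end{proof}

\section{The Riemannian Distance}\label{section:main}

In this section and the next we are in case (R). We recall two facts about lattices.

First, there is a decomposition $X=X_1\times\cdots\times X_r$, unique up to order, such that $\G_i:=\G\cap\Isom(X_i)^\circ$ is an irreducible lattice in $\Isom(X_i)^\circ$ (\cite{raghunathan}, Ch.\ V). The product of the $\G_i$ is normal and of finite index in $\G$.

Second, if $\G_i$ is nonuniform and $X_i$ has rank at least two, then Margulis' arithmeticity theorem applies (\cite{margulis}, Ch.\ IX; see \cite{morris}, \S5.3, for the nonuniform case). It gives a connected adjoint $\QQ$-simple group $\Gcal$, isotropic over $\QQ$, such that $\Gcal(\RR)^\circ=\Isom(X_i)^\circ$ and $\G_i$ is commensurable with $\Gcal(\ZZ)$.

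\begin{definition}
The metric of $X$ is \emph{balanced} for $\G$ if on every $X_i$ for which $\G_i$ is nonuniform, it is a constant multiple of the Killing metric.
\end{definition}

So the Killing metric is balanced for every lattice, and there is no condition if $X$ is irreducible. We can now state our main result.

\begin{theorem}\label{thm:main}
For a lattice $\G\subset\Isom(X)$ the following are equivalent:
\begin{enumerate}
\item[$(i)$] The metric of $X$ is balanced for $\G$.
\item[$(ii)$] $\G$ has a reduction pair.
\item[$(iii)$] Every Dirichlet domain $D(y)$ of $\G$ is finite-sided, and the number of neighbors of $y$ is bounded independently of $y$.
\item[$(iv)$] Some Dirichlet domain of $\G$ is finite-sided.
\end{enumerate}
\end{theorem}

The implication $(ii)\Rightarrow(iii)$ is Proposition \ref{prop:consequences} and $(iii)\Rightarrow(iv)$ is trivial. We prove $(i)\Rightarrow(ii)$ here and $(iv)\Rightarrow(i)$ in Section \ref{section:unbalanced}. The link with Section \ref{section:cones} is the following formula.

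\begin{lemma}\label{lemma:ssli}
If $\lambda_1,\dots,\lambda_N$ are positive numbers with product $1$, then
\[
\sum_{i=1}^N(\log\lambda_i)^2=2\int_0^\infty\log\frac{\prod_i(1+s\lambda_i)}{(1+s)^N}\,\frac{ds}{s}.
\]
\end{lemma}
\begin{proof}
Put $f(R):=\int_0^R\log(1+s)\,ds/s$. Since $\log(1+s)=\log s+O(1/s)$ for large $s$, there is a constant $c$ with $f(R)=\frac12(\log R)^2+c+o(1)$ as $R\to\infty$. The integral of the lemma, taken up to $R$, equals
\[
\sum_i\big(f(R\lambda_i)-f(R)\big)=\log R\sum_i\log\lambda_i+\tfrac12\sum_i(\log\lambda_i)^2+o(1),
\]
and $\sum_i\log\lambda_i=0$.
\end{proof}

\begin{proposition}\label{prop:arithmetic}
Let $\Gcal$, $\G$ and $X$ be as in Section \ref{section:cones} and give $X$ its Killing metric. Then $\G$ has a reduction pair.
\end{proposition}
\begin{proof}
Let $\gf$ be the adjoint representation and $N$ its dimension. If $\theta$ is the Cartan involution at $o$, then the tensor $u$ inverse to the form $-B(\cdot,\theta\cdot)$ makes $\gf$ a model. If $\theta Y=-Y$ and $x=\exp(Y)o$, then $u_xu_o^{-1}=\exp(2\ad Y)$ and $d(x,o)^2=\tr\big((\ad Y)^2\big)$. By invariance it follows that for any $x,y\in X$ the eigenvalues $\lambda_i$ of $u_xu_y^{-1}$ are positive, have product $1$, and satisfy $\sum_i(\log\lambda_i)^2=4d(x,y)^2$. Their $k$th elementary symmetric function is $t_{\wedge^k\gf}(x,y)$. So by Lemma \ref{lemma:ssli},
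\[
d(x,y)^2=\frac12\int_0^\infty\log\frac{\sum_{k=0}^N t_{\wedge^k\gf}(x,y)s^k}{(1+s)^N}\,\frac{ds}{s}.
\]
The integrand is increasing in each $t_{\wedge^k\gf}(x,y)$. Now let $F$ be given by Theorem \ref{thm:dickson} for the models $\wedge^k\gf$, $k=0,\dots,N$. Then for every $\g\in\G$ there is a $\varphi\in F$ with $d(x,\varphi y)\le d(x,\g y)$ for all $x,y\in\Sf$.
\end{proof}

In rank one a lattice need not be arithmetic, but a direct argument is available.

\begin{proposition}\label{prop:rankone}
If $X$ has rank one, then every nonuniform lattice $\G\subset\Isom(X)^\circ$ has a reduction pair.
\end{proposition}
\begin{proof}
A point $\xi$ at infinity is a \emph{cusp} if $\G$ meets its horospherical group $N_\xi$ in a cocompact subgroup $\Lambda_\xi$. By Garland and Raghunathan \cite{gr}, the cusps form finitely many $\G$-orbits, and they are the centers of a $\G$-invariant family of disjoint open horoballs $B_\xi$ on whose complement $\G$ acts cocompactly. In particular, $\Lambda_\xi$ has finite index in $\G_\xi$. Let $h_\xi$ be the signed distance to $\partial B_\xi$, positive inside $B_\xi$. It is a concave function.

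At a cusp $\xi$ we use the standard half space coordinates $x=(n_x,u_x)\in N_\xi\times\RR_{>0}$. The group $N_\xi$ has exponential coordinates $(z,v)$, where $v$ is the central part and $z$ is absent if $N_\xi$ is abelian. For a suitable scaling of the metric and suitable Euclidean norms, the distance is given by
\begin{equation}\label{eq:rankone}
4u_xu_y\cosh^2\tfrac12d(x,y)=(u_x+u_y+|z|^2)^2+|v|^2,\qquad (z,v)=n_x^{-1}n_y
\end{equation}
(see \cite{ady}, \S2). The points at infinity other than $\xi$ are parameterized by $N_\xi$. The horoballs centered at the identity element are the sets $(u+|z|^2)^2+|v|^2<cu$, where $c$ is the supremum of $u$ on the horoball.

For each $\xi$ in a set of representatives of the cusps, choose an open set $\Sf_\xi=\{n_x\in\omega_\xi,\ u_x>u_0\}$ with $\omega_\xi$ relatively compact and $u_0>0$. We take these so large that their union $\Sf$ satisfies $\G\Sf=X$. Let $x\in\Sf_\xi$ and $y\in\Sf_\eta$, and let $\g$ minimize $d(x,\g y)$. We show that $\g$ lies in a finite set. Below, `bounded' means bounded independently of $x$, $y$ and $\g$.

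\medskip
\emph{Step 1. The $N_\xi$-coordinate of $\g y$ is bounded.}

The group $\Lambda_\xi$ meets the center of $N_\xi$ in a lattice and projects to a lattice in the quotient by the center. Let $R$ exceed the covering radii of both, and put $(z,v)=n_x^{-1}n_{\g y}$. No element of $\Lambda_\xi\g y$ is closer to $x$ than $\g y$. Using central elements we get from \eqref{eq:rankone} that $|v|\le R$. Using arbitrary elements we get $(w+|z|^2)^2\le(w+R^2)^2+R^2$, where $w=u_x+u_{\g y}$, and hence $|z|^4\le R^4+R^2$. As $n_x$ is bounded, so is $n_{\g y}$.

\medskip
\emph{Step 2. The case $\g\eta=\xi$.}

Then $\g=\lambda\g_1$, with $\lambda\in\Lambda_\xi$ and $\g_1$ in a fixed finite set of elements taking $\eta$ to $\xi$. The $N_\xi$-coordinate is bounded on $\g_1\Sf_\eta$. So $\lambda$ is bounded by Step 1.

\medskip
\emph{Step 3. The case $\g\eta\ne\xi$.}

Let the geodesic from $\xi$ to $\g\eta$ meet $\partial B_\xi$ in $p$ and $\partial B_{\g\eta}$ in $\g q$, and put $\ell=d(p,\g q)$. The concave function $h_\xi+h_{\g\eta}$ is critical along this geodesic, so its maximum is $-\ell$. Hence
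\[
d(x,\g y)\ge h_\xi(x)-h_\xi(\g y)\ge h_\xi(x)+h_\eta(y)+\ell .
\]
On the other hand, $d(x,\g y)\le d(x,y)$, and $d(x,y)-h_\xi(x)-h_\eta(y)$ is bounded from above: descend vertically from $x$ and $y$ to height $u_0$. So $\ell$ is bounded.

The point $\g y$ lies within bounded distance of the horoball $B_{\g\eta}$, which is disjoint from $B_\xi$. So it lies in a horoball centered at $\g\eta$ on which $u$ is bounded. By Step 1 and the description of horoballs, the $N_\xi$-coordinate of $\g\eta$ is then bounded. This means that $p$ is bounded. Since $\g^{-1}$ minimizes $d(y,\g^{-1}x)$, the same argument shows that $q$ is bounded. As $d(p,\g q)$ is bounded too, $\g$ lies in a finite set.
\end{proof}

\begin{proof}[Proof of $(i)\Rightarrow(ii)$ in Theorem \ref{thm:main}]
Each $\G_i$ has a reduction pair on $X_i$. If $\G_i$ is uniform this is \ref{prop:permanence}-$(i)$, and if it is nonuniform of rank one it is \ref{prop:rankone}. Otherwise $X_i$ carries a multiple of the Killing metric and $\G_i$ has a normal arithmetic subgroup of finite index, so that \ref{prop:arithmetic} and \ref{prop:permanence}-$(iii)$ apply. By \ref{prop:permanence}-$(ii)$ the product of the $\G_i$ has a reduction pair, and by \ref{prop:permanence}-$(iii)$ so has $\G$.
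\end{proof}

Since both points are allowed to vary in a reduction pair, we also obtain the following. The real exponential field $\RR_{\exp}$ is o-minimal by Wilkie \cite{wilkie}.

\begin{corollary}
Let $M=\G\backslash X$, with $\G$ a torsion free lattice for which the metric is balanced. Then $M$ is homeomorphic to a set definable in $\RR_{\exp}$ in such a way that its distance function is definable. In particular, the metric balls of $M$ and the cut loci of its points fall into finitely many homeomorphism types.
\end{corollary}
\begin{proof}
The map $x\mapsto u_x$ for the adjoint representation realizes $X$ as a closed semialgebraic set on which isometries act linearly. On each irreducible factor, $d^2$ is a multiple of a sum of squared logarithms of eigenvalues. So $d$ is definable, and hence so is a finite-sided Dirichlet domain $D$. The space $M$ is the quotient of $D$ by the closed equivalence relation given by the finitely many $\g$ with $\g D\cap D\neq\emptyset$. This relation is definably proper, so that the quotient is a definable set (\cite{dries}, Ch.\ 10). As $D$ is covered by finitely many translates of $\Sf$, the distance of $M$ pulls back to a minimum of finitely many functions $d(x,\g y)$ on $D\times D$. So it is definable.

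A point $q$ is in the cut locus of $p$ precisely when no $q'\ne q$ satisfies $d_M(p,q)+d_M(q,q')=d_M(p,q')$. So the cut loci, like the balls, form a definable family. Such a family has finitely many homeomorphism types (\cite{dries}, Ch.\ 9).
\end{proof}

\section{Unbalanced Metrics}\label{section:unbalanced}

We now prove $(iv)\Rightarrow(i)$. For an unbalanced metric, the distance to a point far out in a cusp is much more sensitive to horospherical displacements in some simple factors than in others. The cusp group has nondiscrete image in the sensitive factors, and this will produce infinitely many sides.

We start with an estimate. Let $\gf$ be the Lie algebra of $\Isom(X)$, let $o\in X$, and identify $T_oX$ with the $(-1)$-eigenspace $\pf$ of the Cartan involution at $o$. Given a nonzero $H\in\pf$, put $a_t:=\exp(tH)$, let $\nf$ be the sum of the positive eigenspaces of $\ad H$, and put $N:=\exp\nf$. We give $\nf$ the Cartan inner product at $o$. For $n\in N$ define
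\[
E_t(n):=d(na_to,o)^2-t^2|H|^2 .
\]

\begin{lemma}\label{lemma:excess}
There is a $\kappa\ge1$ such that for every $n\in N$ and all sufficiently large $t$ (depending on $n$),
\[
\kappa^{-1}t\,|\Ad(a_t^{-1})\log n|^2\le E_t(n)\le\kappa\, t\,|\Ad(a_t^{-1})\log n|^2 .
\]
\end{lemma}
\begin{proof}
Put $e:=H/|H|$ and let $\beta$ be the Busemann function of the ray $a_to$, with $\beta(o)=0$. It is smooth and $N$-invariant. Its gradient at $o$ is $-e$, and its Hessian at $o$ is the nonnegative square root of $(\ad e)^2|\pf$. This Hessian is positive definite on the tangent space of $No$.

For $g\in N$ near $1$ write $go=\exp(v)o$ with $v\in\pf$. Then $v$ differs by $O(|\log g|^2)$ from the tangent vector of $No$ defined by $\log g$. Since $\beta(go)=0$, Taylor's formula gives
\[
\la e,v\ra=\tfrac12\Hess\beta(v,v)+O(|v|^3).
\]
So $\la e,v\ra$ and $|v|^2$ are both comparable to $|\log g|^2$.

The function $f_t(p):=d(p,a_t^{-1}o)-t|H|$ is convex, vanishes at $o$ and has gradient $e$ there. Since the curvature is bounded, its Hessian is bounded on the unit ball around $o$, uniformly for $t|H|\ge2$. So $\la e,v\ra\le f_t(go)\le\la e,v\ra+O(|v|^2)$, and $f_t(go)$ is comparable to $|\log g|^2$, uniformly in such $t$. Now take $g=a_t^{-1}na_t$, which tends to $1$, and note that $E_t(n)=f_t(go)\big(f_t(go)+2t|H|\big)$.
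\end{proof}

\begin{proof}[Proof of $(iv)\Rightarrow(i)$ in Theorem \ref{thm:main}]
Suppose that $\G_1$ is nonuniform and that the metric of $X_1$ is not a multiple of the Killing metric. It is then of the form $\sum_vc_vB_v$, where $v$ indexes the simple ideals $\gf_v$ of the Lie algebra of $\Isom(X_1)$ and the $c_v>0$ are not all equal. Let $c$ be the largest and $c'$ the second largest value among them, and put $I:=\{v\,|\,c_v=c\}$. A subscript $I$ will denote the component in the factors indexed by $I$.

There are at least two factors, so $\G_1$ is commensurable with $\Gcal(\ZZ)$ for an isotropic $\QQ$-simple group $\Gcal$. Its rational Lie algebra is simple and therefore projects injectively to each $\gf_v$. We fix a $\G$-orbit $\mathcal O\subset X$ and show that its Dirichlet domains are not finite-sided.

\medskip
\emph{Step 1. The choice of a center and of a ray.}

The derivative $h$ of a nontrivial $\QQ$-cocharacter of $\Gcal$ defines a grading $\gf=\bigoplus_j\gf^j$ by the integer eigenvalues of $\ad h$. For $i\ge1$ the space $\gf^{\ge i}$ is a rational subspace of the Lie algebra of $\Gcal$. Let $w$ be a rational generator of the line $\bigotimes_{i\ge1}\wedge^{\rm top}\gf^{\ge i}$, regarded as a vector in a tensor representation of $\Gcal$. Each $x\in X$ defines a norm $\|\cdot\|_x$ on that representation by its Cartan inner product, and $\|w\|_{gx}=\|g^{-1}w\|_x$ for $g\in\Gcal(\RR)^\circ$. The norm only depends on the $X_1$-component of $x$, and $\Gcal(\ZZ)w$ lies in a lattice. So $x\mapsto\|w\|_x$ attains a minimum on $\mathcal O$, say at $o$.

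Put $\nf:=\gf^{\ge1}$ and $N:=\exp\nf$. After conjugating $h$ by an element of $N$ we may assume that $h\in\pf=T_oX$. This does not change the spaces $\gf^{\ge i}$. Every $y\in X$ is uniquely of the form
\[
y=n\exp(Y)o,\qquad n\in N,\ Y\in\gf^0\cap\pf,
\]
and the projection $y\mapsto\exp(Y)o$ does not increase distances. The group $N$ fixes $w$, and $Y$ acts on $w$ by the scalar $\sum_{j>0}j\tr(\ad Y|\gf^j)=\frac12B(h,Y)$. So $\|w\|_y=e^{-B(h,Y)/2}\|w\|_o$, and hence $B(h,Y)\le0$ if $y\in\mathcal O$.

We take $H:=\sum_vc_v^{-1}h_v$, so that $\la H,Y\ra=B(h,Y)$. The element $H$ is central in $\gf^0$ and acts on $\gf^j\cap\gf_v$ by $j/c_v$. So it defines the same group $N$, and Lemma \ref{lemma:excess} applies. For $y=n\exp(Y)o\in\mathcal O$, $z\in N$ and $t\ge0$, projection gives
\begin{equation}\label{eq:levi}
d(za_to,y)^2\ge|tH-Y|^2\ge t^2|H|^2+|Y|^2 .
\end{equation}
In particular $E_t\ge0$. It is also clear that $E_t$ is additive over the simple factors.

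\medskip
\emph{Step 2. Let $m$ be the largest eigenvalue of $\ad h$ and put $\zf:=\gf^m$. There exist $\g\in\G\cap\exp\zf$ with $\g_I\ne1$ arbitrarily close to $1$.}

The subalgebra $\zf$ is abelian and rational, so that $\G\cap\exp\zf$ is a lattice in $\exp\zf$. The rational points of $\zf$ project injectively to each $\gf_v$. So all components $\zf_v$ are nonzero, and the lattice has an image of rank $\dim\zf>\dim\zf_I$ in $\zf_I$. This image is not discrete.

\medskip
\emph{Step 3 (Conclusion).}

Let $S\subset\mathcal O-\{o\}$ be finite. Choose $\g$ as in Step 2, with $z:=\g_I$ so close to $1$ that
\begin{equation}\label{eq:small}
\kappa|\log z|<|\log(n_I^{-1}z)|\quad\text{whenever } n\in N,\ no\in S,\ n_I\ne1 .
\end{equation}
Put $x_t:=za_to$. We claim that for large $t$ this point satisfies the inequalities attached to $S$ but is not in $D(o)$. We have $d(x_t,o)^2=t^2|H|^2+E_t(z)$, and by Lemma \ref{lemma:excess},
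\[
\kappa^{-1}te^{-2mt/c}|\log z|^2\le E_t(z)\le\kappa\, te^{-2mt/c}|\log z|^2 .
\]

Let $y=n\exp(Y)o\in S$. If $Y\ne0$, then $d(x_t,y)>d(x_t,o)$ for large $t$ by \eqref{eq:levi}, because $E_t(z)\to0$. If $Y=0$, then $d(x_t,y)^2=t^2|H|^2+E_t(n^{-1}z)$. When $n_I=1$ we have $E_t(n^{-1}z)=E_t(n^{-1})+E_t(z)\ge E_t(z)$. When $n_I\ne1$ we use that the eigenvalues of $\ad H$ on $\nf_I$ are at most $m/c$. Together with \eqref{eq:small} this gives
\[
E_t(n^{-1}z)\ge\kappa^{-1}te^{-2mt/c}|\log(n_I^{-1}z)|^2>E_t(z).
\]
So for large $t$ the inequalities attached to $S$ hold at $x_t$.

Finally, $\log(\g^{-1}z)$ lies in $\sum_{v\notin I}\zf_v$, where the eigenvalues of $\ad H$ are at least $m/c'$. So $E_t(\g^{-1}z)=O(te^{-2mt/c'})$, which is less than $E_t(z)$ for large $t$. This says that $x_t$ is strictly closer to $\g o$ than to $o$.
\end{proof}

\begin{example}
Let $k$ be a number field with ring of integers $\mathcal O_k$. The group $\operatorname{PSL}(2,\mathcal O_k)$ acts on a product of hyperbolic planes and hyperbolic $3$-spaces, one for each real resp.\ complex place. A metric on this product is Einstein precisely when, up to a common factor, the planes have curvature $-1$ and the $3$-spaces have curvature $-\frac12$. For these metrics all Dirichlet domains are finite-sided, and for any other none is. In particular, if $k$ has both a real and a complex place, then the customary choice of curvature $-1$ on every factor gives only infinite-sided domains.
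\end{example}

\section{The Domains of Selberg}\label{section:selberg}

In this section we are in case (S) and write $V=\RR^n$. If $n=2$, then $\delta$ is an increasing function of the distance and Theorem \ref{thm:main} applies. Uniform lattices are covered by \ref{prop:permanence}-$(i)$. We therefore assume that $n\ge3$ and that $\G$ is nonuniform.

By Margulis' theorem, $\G$ is commensurable with $\Gcal(\ZZ)$ for an isotropic $\QQ$-form $\Gcal$ of $\SL(n,\RR)$. The Galois group of $\QQ$ acts on the Dynkin diagram of $\Gcal$, and we say that $\G$ is of \emph{inner} or \emph{outer type} according as this action is trivial or not. In the inner case $\Gcal$ is the group of elements of reduced norm one in a central simple $\QQ$-algebra. In the outer case it is the special unitary group of a hermitian form over a division algebra with real quadratic center (see \cite{tits}).

\begin{theorem}\label{thm:selberg}
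Let $\G\subset\SL(n,\RR)$, $n\ge3$, be a nonuniform lattice and let $\delta(x,y)=\tr(xy^{-1})$. If $\G$ is of inner type, then every $D(y)$ is finite-sided and the number of neighbors of $y$ is bounded independently of $y$. If $\G$ is of outer type, then no $D(y)$ is finite-sided.
\end{theorem}

For the second assertion we need a property of the boundary points of a finite-sided domain. Fix $y\in X$ and let $\xi$ be the linear form $x\mapsto\tr(xy^{-1})$ on $\sym^2V$. Call a positive semidefinite $x\in\sym^2V$ \emph{reduced} if $\xi(x)\le\xi(\g x)$ for all $\g\in\G$. So $D(y)$ is the set of reduced points of $X$.

\begin{lemma}\label{lemma:boundary}
Suppose that $D(y)$ is finite-sided. Let $U\subset V$ be a subspace for which $\sym^2U$ contains a reduced tensor $x_0$ that is positive definite as an element of $\sym^2U$. Let $\Delta$ be the closure in $\GL(U)$ of the image of the $\G$-stabilizer of $U$. Then the Lie algebra of $\Delta$ contains no $Y\ne0$ with $Y^2=0$.
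\end{lemma}
\begin{proof}
Let $D(y)$ be defined by the inequalities $\xi(x)\le\xi(sx)$, with $s$ in a finite set $S\subset\G$. Any semidefinite $x$ that satisfies these is reduced. For $x+\varepsilon y$ is definite and satisfies them too, so it is reduced for every $\varepsilon>0$.

Let $Y$ be in the Lie algebra of $\Delta$ and write $Y\cdot x=Yx+xY^t$. Suppose that $x\in\sym^2U$ is reduced and that $\g\in\G$ satisfies $\xi(\g x)=\xi(x)$. Then $\xi(\g gx)\ge\xi(\g x)$ for all $g\in\Delta$, and differentiation gives
\begin{equation}\label{eq:critical}
\xi\big(\g(Y\cdot x)\big)=0 .
\end{equation}
Apply this to $x_0$, with $\g=1$ and with every $s\in S$ whose inequality is an equality at $x_0$. We find that $x_\varepsilon:=x_0+\varepsilon Y\cdot x_0$ satisfies all the inequalities from $S$ when $\varepsilon$ is small. It is also a positive definite element of $\sym^2U$, and so it is reduced.

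Now apply \eqref{eq:critical} to $x_\varepsilon$ and $\g=1$. This gives $\xi\big(Y\cdot(Y\cdot x_0)\big)=0$. If $Y^2=0$, then $Y\cdot(Y\cdot x_0)=2Yx_0Y^t$ is semidefinite. As $\xi$ is positive on every nonzero semidefinite tensor, it follows that $Y=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:selberg}]
Suppose first that $\G$ is of inner type, with algebra $A$. Replacing $A$ by its opposite if necessary, we may assume that the identification of $\Gcal(\RR)$ with $\SL(n,\RR)$ comes from one of $A\otimes\RR$ with $\operatorname{End}(V)$. Left multiplication on $A$ is a representation defined over $\QQ$ which over $\RR$ is $V^{\oplus n}$. The sum of $n$ copies of the base point $o\in X$ makes it a model, and $t_A=n\delta$. By Theorem \ref{thm:dickson}, every arithmetic subgroup of $\Gcal(\QQ)$ has a reduction pair for $\delta$. Now use \ref{prop:permanence}-$(iii)$ and \ref{prop:consequences}.

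From now on $\G$ is of outer type. Let $\Pcal$ be a maximal proper parabolic $\QQ$-subgroup of $\Gcal$, with unipotent radical $N=\exp\nf$. Its type is a single Galois orbit of nodes of the Dynkin diagram, say $\{r,n-r\}$ with $r\le n/2$. So $\Pcal(\RR)$ is the stabilizer of a flag $W\subset U\subset V$ with $\dim W=r$ and $\dim U=n-r$. We verify that $U$ violates Lemma \ref{lemma:boundary}.

\medskip
\emph{Step 1. After replacing $y$ by a point of its orbit, $\sym^2U$ contains a reduced positive definite element.}

Give $V$ the inner product $y^{-1}$, so that $\xi(vv^t)=\|v\|^2$. Let $w_W$ and $w_U$ generate the top exterior powers of $W$ and $U$, and let $w_\nf$ be a rational generator of that of $\nf$. Put $\phi(g):=\|gw_W\|\,\|gw_U\|$. For $p\in\Pcal(\RR)$ a computation with block matrices gives
\[
\det(\Ad p\,|\,\nf)=\big(\det(p|W)\det(p|U)\big)^{n-r}.
\]
By the Iwasawa decomposition, $\phi(g)^{n-r}$ is therefore a constant multiple of $\|gw_\nf\|$. As $\G w_\nf$ lies in a finite union of lattices, $\phi$ attains a minimum on $\G$, say at $\g_0$. After replacing $y$ by $\g_0^{-1}y$ we have $\phi(\g)\ge\phi(1)$ for all $\g\in\G$.

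Let $e_1,\dots,e_n$ be an orthonormal basis of $W$ followed by an orthonormal basis of $U$, and put $x_0:=\sum_ie_ie_i^t$. This is a positive definite element of $\sym^2U$. By the inequality of the means and Hadamard's inequality,
\[
\xi(\g x_0)=\sum_{i=1}^n\|\g e_i\|^2\ge n\Big(\prod_{i=1}^n\|\g e_i\|\Big)^{2/n}\ge n\Big(\frac{\phi(\g)}{\phi(1)}\Big)^{2/n}\ge n=\xi(x_0).
\]
So $x_0$ is reduced.

\medskip
\emph{Step 2. The Lie algebra of $\Delta$ contains a nonzero element of square zero.}

Suppose $W\ne U$. Then
\[
\nf/[\nf,\nf]=\Hom(U/W,W)\oplus\Hom(V/U,U/W).
\]
The two summands are the irreducible modules for the Levi quotient that belong to the nodes $r$ and $n-r$, and so the Galois group interchanges them. The image of $\G\cap N$ is a lattice of rational points in this space. If its projection to the first summand were not dense, then by Kronecker's theorem a nonzero rational linear form would vanish on the second summand. Such a form also vanishes on the Galois conjugate summand, which is absurd. So $\Delta$ contains $1+Y$ for every $Y\in\Hom(U/W,W)$.

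Suppose $W=U$, so that $r=n/2\ge2$. The derived group of a Levi $\QQ$-subgroup of $\Pcal$ has real points $\SL(U)\times\SL(V/U)$, and the Galois group interchanges its two factors. So $\G$ meets it in an irreducible lattice, and this has dense projection to $\SL(U)$ (\cite{raghunathan}, Ch.\ V). Hence $\Delta\supset\SL(U)$.

In either case Lemma \ref{lemma:boundary} shows that $D(y)$ is not finite-sided.
\end{proof}

\begin{example}
Let $\G$ be the group of $g\in\SL(3,\ZZ[\sqrt2])$ that preserve the form $x_1\bar x_3+x_2\bar x_2+x_3\bar x_1$, where the bar denotes Galois conjugation. This is a nonuniform lattice of outer type in $\SL(3,\RR)$. All its Riemannian Dirichlet domains are finite-sided and none of its Selberg domains is. For $\SL(3,\ZZ)$ the domains of both kinds are finite-sided.
\end{example}

\begin{question}
The proof of Proposition \ref{prop:arithmetic} works for any function on $X\times X$ that is increasing in finitely many of the $t_U$. For which invariant Finsler metrics on $X$ does an arithmetic group have a reduction pair?
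\end{question}

\end{document}
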